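\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\adj}{adj}

\title{Manin's conjecture for nets of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11D45, 11P55, 14G05}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant, for the total space of any net of quadrics over $\QQ$ with smooth discriminant curve in $N\geq 6$ variables, $N\neq 7$. For $N=6$ the circle method and the geometry of numbers break down at the same point. We pass this point using Hecke $L$-functions attached to quartic del Pezzo surfaces.
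\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a smooth Fano variety over $\QQ$ with Zariski dense rational points, and let $H$ be an anticanonical height. Manin's conjecture \cite{FMT} predicts that, outside a suitable exceptional set, the number of points of height at most $B$ is asymptotic to $c_{V,H}B\log(B)^{\rho-1}$. Here $\rho$ is the Picard rank of $V$ and $c_{V,H}$ is the constant of Peyre \cite{Pey}. In small dimension, most proofs lift the problem to a universal torsor and read its equations as congruences. The work of Le Boudec \cite{LB} on a singular quartic del Pezzo surface is an example. This approach requires that, whatever the relative sizes of the variables, some of them are long enough to be counted when the others are fixed.

Hypersurfaces of bidegree $(1,2)$ have become a testing ground for the limits of this principle. The conjecture was proved for smooth such surfaces in $\PP^1\times\PP^2$, under a hypothesis on the Galois action, by Heath-Brown and Loughran \cite{HBL}. It was proved for a family of diagonal threefolds in $\PP^1\times\PP^3$ by Bonolis, Browning and Huang \cite{BBH}, and for the diagonal fivefold in $\PP^3\times\PP^3$ by Browning and Heath-Brown \cite{BHB}. The general results given by the circle method \cite{Sch,Hu,Hoc} require both projective factors to have large dimension. Over the base $\PP^2$, Le Boudec \cite{LB2} found the order of magnitude for a diagonal threefold, and Browning and Verzobio \cite{BV} have recently studied upper bounds for diagonal fourfolds.

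We obtain an asymptotic formula over the base $\PP^2$ without any diagonal structure. Let $A_1,A_2,A_3$ be symmetric integral matrices of size $N$, and put
\[
A(x)=x_1A_1+x_2A_2+x_3A_3,\qquad f(x)=\det A(x),\qquad Q(y)=(y^TA_iy)_{1\leq i\leq 3}.
\]
Let $V\subset\PP^2\times\PP^{N-1}$ be defined by
\[
F(x,y):=y^TA(x)y=x\cdot Q(y)=0.
\]
We assume throughout that the plane curve $f=0$ is smooth, as it is for a general net. Then $V$ is a smooth Fano variety with $\rho=2$. For primitive integral $x$ and $y$, the function $H(x,y)=|x|^2|y|^{N-2}$ is an anticanonical height, where $|\cdot|$ is the Euclidean norm. Let $U\subset V$ be given by $f(x)\neq0$ and $Q(y)\neq0$, and let $N_{U,H}(B)$ be the number of points of $U(\QQ)$ of height at most $B$.

\begin{theorem}\label{main}
Assume that $N\geq6$ and $N\neq7$. Then, for $B\geq2$,
\[
N_{U,H}(B)=c_{V,H}B\log(B)+O(B),
\]
where $c_{V,H}>0$ is Peyre's constant.
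\end{theorem}

The main case is $N=6$, where the base locus of the net is a K3 surface of degree eight. Suppose that $|x|\asymp X$ and $|y|\asymp Y$. As in \cite{BHB}, one may fix $y$ and count $x$ in a lattice, or fix $x$ and count $y$ on a quadric. For $N=6$ the first method works for $X\geq Y^{1+\eps}$ and the second for $X\leq Y^{1-\eps}$. We push the second one up to $X=Y^{1+\eta}$, so that the two ranges overlap.

To do so we look for cancellation between the moduli of the circle method, an idea which goes back to Hooley \cite{Hoo}. After Poisson summation in $x$ and $y$, each frequency $(h,m)$ determines a pencil in the net and a hyperplane, hence a quartic del Pezzo surface. The sum over the moduli is governed by the quadratic character which describes the rulings of the five quadric cones containing this surface. We control it with the following result of Liu \cite[Theorem 17.1]{Liu}, which extends \cite{OAI}.

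\medskip
\noindent\textbf{Theorem A.} \emph{There is an absolute constant $\theta_0<1$ such that no $L$-function of a finite order Hecke character of a number field vanishes for $\Re(s)>\theta_0$.}
\medskip

These two references are recent preprints. They are used only for $N=6$ and $N=9$. Our method does not reach $N\in\{4,5,7\}$, and it gives no new case of the conjecture for del Pezzo surfaces themselves.

Section~2 contains the arithmetic lemmas. Sections~3 and~4 describe the torsor and Peyre's constant, and Theorem~\ref{main} is proved in Section~5. Implied constants may depend on the net and on $\eps$. The letters $c,\delta$ denote small positive constants and $C$ a large one; they may change from line to line.

\section{Arithmetic lemmas}

Since $\partial f/\partial x_i=\operatorname{tr}(A_i\adj A(x))$, we have $\adj A(x)\neq0$ for every complex $x\neq0$. On the curve $f=0$, the kernel of $A(x)$ is therefore spanned by one vector $y$, the matrix $\adj A(x)$ is proportional to $yy^T$, and $Q(y)\neq0$. It follows that $V$ is smooth and that $Q=0$ is a smooth complete intersection. We introduce the dual form
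\[
D(x,m)=m^T\adj A(x)\,m .
\]

We shall use three known bounds.
\begin{itemize}
\item A quadratic form of rank at least $3$ in $N$ variables has $O(L^{N-2+\eps})$ integral zeros of size at most $L$ \cite[Theorem 2]{HB2}.
\item An irreducible ternary form of degree $k$ has $O(L^{2/k+\eps})$ primitive zeros of size at most $L$ \cite[Theorem 3]{HB2}. This bound and the previous one are uniform in the coefficients.
\item A fixed thin subset of $\ZZ^s$ has density $O(L^{-1/3})$ in any cube of side $L$, by the large sieve \cite[Chapter 13]{Ser}.
\end{itemize}

\begin{lemma}\label{dual}
The polynomial $D$ is irreducible, and $D(\cdot,m)\neq0$ for every complex $m\neq0$. For $X,L\geq1$, the number of integral $(x,m)$ with $x$ primitive, $|x|\leq X$, $0<|m|\leq L$ and $D(x,m)=0$ is
\[
\ll (XL)^\eps\,(XL^N+X^2L^{N-2}).
\]
\end{lemma}

\begin{proof}
As a quadratic form in $m$, the polynomial $D$ is nonsingular and has coprime coefficients, so it is irreducible. If $D(\cdot,m)=0$, then $\adj A(x)m$ vanishes on the curve $f=0$. Its entries have degree $N-1$, so they vanish identically and $m=0$.

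For each $m\neq0$, there are $O(X^{1+\eps})$ zeros $x$ outside the rational lines contained in $D(\cdot,m)=0$. Suppose that there is such a line. Then $m$ is orthogonal to the kernel vectors at the points where it meets $f=0$. These vectors are independent, being eigenvectors for distinct eigenvalues, so the line is a tangent. If it meets the curve in $N-1$ distinct points, it determines $m$ up to scaling, and $m$ lies on a fixed affine surface. There are only finitely many other tangents, and each rational one confines $m$ to a fixed nonsingular quadric. This leaves $O(L^{N-2+\eps})$ vectors $m$, each with $O(X^2)$ zeros.
\end{proof}

The next two lemmas use resultants in the manner of Ekedahl's sieve \cite{Eke}. In inequalities we treat $\gcd(0,0)$ as infinite.

\begin{lemma}\label{gcd}
\emph{(i)} Let $G\in\ZZ[z]$ have bounded degree and let $e\mid d$. The integers $z$ with $d\mid G(z)$ and $\gcd(d,G'(z))=e$ lie in $O(d^\eps)$ classes modulo $d/e$.

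\emph{(ii)} Let $G_1,G_2$ be fixed coprime nonconstant integral polynomials in $s$ variables. In a cube of side $L$ contained in $[-L^{10},L^{10}]^s$, the points with $\gcd(G_1,G_2)>Z$ have density $O(L^\eps(Z^{-c}+L^{-1}))$.
\end{lemma}

\begin{proof}
We have $G'/G=\sum_\alpha(z-\alpha)^{-1}$. So if $p\mid d/e$, some root $\alpha\in\overline{\QQ}_p$ satisfies $|z-\alpha|_p\leq|G(z)/G'(z)|_p\leq|d/e|_p$. This proves (i).

For (ii), cover the cube by parallel lines along which $G_1$ has full degree $k$, and hence a constant leading coefficient. The resultant of $G_1$ and $G_2$ along the line vanishes for a proportion $O(1/L)$ of the lines. On any other line, $d=\gcd(G_1,G_2)$ divides this resultant and takes $O(L^\eps)$ values. By considering the nearest $p$-adic roots, we see that the solutions of $d\mid G_1$ lie in $O(L^\eps)$ classes to a modulus $\gg d^{1/k}$.
\end{proof}

\begin{lemma}\label{tail}
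Let $1\leq X\leq Y^2$, $Z\geq1$ and let $m$ be integral with $0<|m|\leq Y^2$. The number of primitive $x$ with $X/4\leq|x|\leq2X$, $f(x)\neq0$ and
\[
\gcd(f(x),2D(x,m))\geq Z\,|f(x/X)|
\]
is $O(Y^\eps(X^2+X^3Z^{-2/3}))$.
\end{lemma}

\begin{proof}
Fix three primitive vectors $a_1,a_2,a_3$ defining distinct points off the curve $f=0$, such that no line through two of them is a tangent. Let $\partial_j$ be the derivative along $a_j$. For $i\neq j$, the forms $f,\partial_if,\partial_jf$ have no common projective zero. Put
\[
d=\gcd(f,2D),\quad \lambda=|f(x/X)|,\quad e_j=\gcd(d,\partial_jf(x)),\quad \mu_j=\lambda+|\partial_jf(x/X)|.
\]
Then $\gcd(e_i,e_j)\ll1$ and $\max(\mu_i,\mu_j)\gg1$, so $e_1e_2e_3\ll d$ and $\mu_1\mu_2\mu_3\gg\lambda$. Hence $e_j/\mu_j\ll(d/\lambda)^{1/3}$ for some $j$.

We count $x$ on the $O(X^2)$ lines parallel to $a_j$. The forms $f$ and $D(\cdot,m)$ are coprime by Lemma~\ref{dual}. So their resultant vanishes on $O(X)$ lines, which contain $O(X^2)$ points. On another line there are $O(Y^\eps)$ choices for $d$, $e_j$ and the dyadic sizes of $\lambda$ and $\mu_j$. By Lemma~\ref{gcd}(i), the parameter of $x$ then lies in $O(Y^\eps)$ classes modulo $d/e_j$. The same argument over $\RR$ places it in $O(1)$ intervals of length $O(X\lambda/\mu_j)$. The line thus contributes $O(Y^\eps(1+X(d/\lambda)^{-2/3}))$.
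\end{proof}

Write $e(t)=\exp(2\pi it)$, let $c_q$ be the Ramanujan sum, and set
\[
S_q(x,m)=\sum_{\substack{a \bmod q\\ \gcd(a,q)=1}}\ \sum_{y\bmod q}e\Big(\frac{aF(x,y)+m\cdot y}{q}\Big).
\]
This sum is unchanged when $m$ is multiplied by a unit modulo $q$, and so it is multiplicative in $q$.

\begin{lemma}\label{gauss}
Let $x$ be primitive, and write $f=f(x)$ and $D=D(x,m)$.
\begin{enumerate}
\item[(i)] We have $S_q(x,m)\ll q^{1+N/2}\gcd(q,f)^{1/2}$.
\item[(ii)] If $S_q(x,m)\neq0$, then $\gcd(q,f)\mid2D$, and $p^{\lfloor k/2\rfloor}\mid D$ whenever $p^k\parallel q$.
\item[(iii)] If $N$ is even and $\gcd(q,2f)=1$, then $S_q(x,m)=q^{N/2}\big(\frac{(-1)^{N/2}f}{q}\big)c_q(D)$.
\item[(iv)] If $N$ is odd and $\gcd(q,2fD)=1$, then $S_q(x,m)=\mu^2(q)q^{(N+1)/2}\big(\frac{(-1)^{(N-1)/2}D}{q}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=A(x)$ and let $K$ be the kernel of $2A$ modulo $q$. The square of the modulus of the sum over $y$ is at most $q^N\#K$. The minors of $A$ of order $N-1$ have bounded greatest common divisor, so $\#K\ll\gcd(q,f)$. This gives (i).

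Translating $y$ by $K$, we see that the sum vanishes unless $2m\equiv2Az \pmod q$ for some $z$. In that case $2D\equiv2f\,m\cdot z\pmod q$. Next let $q=p^k$ and $j=\lfloor k/2\rfloor$. Translating $a$ and $y$ by multiples of $p^{k-j}$, we see that only the pairs with $F(x,y)\equiv0$ and $m\equiv-2aAy\pmod{p^j}$ contribute. For these, $D\equiv4a^2fF(x,y)\equiv0\pmod{p^j}$. This gives (ii).

Finally, (iii) and (iv) follow by diagonalizing $A$ and evaluating the Gauss sums.
\end{proof}

Fix $\theta$ with $\max(\theta_0,3/4)<\theta<1$. Let $\psi$ be a nontrivial finite order Hecke character of a field of bounded degree, and let $\mathfrak q$ be the conductor of $L(s,\psi)$, including the discriminant of the field. Littlewood's classical argument, which uses the Borel--Carath\'eodory and three circles theorems, deduces from Theorem~A that
\begin{equation}\label{lind}
L(s,\psi)\ll(\mathfrak q(1+|s|))^\eps\qquad(\Re(s)\geq\theta).
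\end{equation}

For the rest of this section $N=6$. For $q$ odd and squarefree, $h\in\ZZ^3$ and $m\in\ZZ^6$, define
\[
b(q;h,m)=\frac1{q^2}\sum_{x\bmod q}\Big(\frac{-f(x)}{q}\Big)c_q(D(x,m))\,e\Big(\frac{h\cdot x}{q}\Big).
\]
By homogeneity, $b$ is unchanged when $h$ is multiplied by a unit, and it is multiplicative in $q$. Let $M_L(h,m)$ be the maximum of
\[
\Big|\sum_{q\leq R}\mu^2(2q)\chi(q)\,b(q;h,m)\Big|
\]
over $R\leq L^3$ and over Dirichlet characters $\chi$ of modulus at most $L$.

\begin{lemma}\label{hecke}
There are $c_0>0$ and a nonzero $\mathcal D\in\ZZ[m]$ such that $D(\cdot,m)$ is irreducible when $\mathcal D(m)\neq0$, and such that, for $L\geq2$,
\[
\sum_{|h|\leq L}\ \sum_{\substack{0<|m|\leq L\\ \mathcal D(m)\neq0}}\frac{M_L(h,m)}{\gcd(m)}\ll L^{12-c_0}.
\]
\end{lemma}

\begin{proof}
We first take $h$ and $m$ generic. Parametrize the line $h\cdot x=0$ by
\[
x(t)=t(0,h_3,-h_2)+(h_3,0,-h_1),
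\]
and write $f_h(t)=f(x(t))$ and $D(x(t),m)=a\prod_{j=1}^5(t-t_j)$. Over $k=\overline{\QQ(h)}$, the sextic $f_h$ has distinct roots $\vartheta_i$ and the pencil $A(x(t))$ can be diagonalized. So there are linear coordinates $\mu_1,\dots,\mu_6$ for $m$ such that
\[
\mu_i^2=D(x(\vartheta_i),m)=a\prod_{j}(\vartheta_i-t_j).
\]
In particular $a,t_1,\dots,t_5$ are algebraically independent over $k$. The six right-hand sides are independent modulo squares in $k(a,t_1,\dots,t_5)$, and the group they generate modulo squares does not contain $f_h(t_1)f_h(t_2)$. We conclude that
\begin{equation}\label{mono}
\begin{gathered}
\text{the quintic has Galois group $S_5$, and}\\
\text{$f_h(t_1)f_h(t_2)$ is not a square in its splitting field.}
\end{gathered}
\end{equation}
This holds over $k(m)$, and hence over $\QQ(h,m)$.

Over $\overline{\QQ(m)}(h)$ the Galois group is a normal subgroup of $S_5$. It is nontrivial because $D(\cdot,m)$ has no linear factor, by the proof of Lemma~\ref{dual}. So it is transitive, and the curve $D(\cdot,m)=0$ is geometrically integral. If $f$ became a square on this curve over $\overline{\QQ(m)}$, it would be an element of $\QQ(m)$ times a square, contradicting \eqref{mono}. So the double cover $z^2=-f(x)$ of the curve is geometrically integral too. Choose $\mathcal D$ so that both curves remain geometrically integral modulo every prime $p\nmid\mathcal D(m)$.

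Now let $h$ and $m$ be integral, with $\mathcal D(m)\neq0$, and put $\phi(x)=\big(\frac{-f(x)}p\big)$. Summing over the multiples of each $x$ gives
\begin{equation}\label{bp}
b(p;h,m)=\sum_{h\cdot x=D=0}\phi(x)-\frac1p\sum_{h\cdot x=0}\phi(x)-\frac1p\sum_{D=0}\phi(x)+\frac1{p^2}\sum\phi(x),
\end{equation}
where the sums run over $\PP^2(\mathbb F_p)$. This is always $O(p^2)$. It is $O(p)$ if $p\nmid m$, by Lemma~\ref{dual}. It is $O(1)$ if $p\nmid h$ and $D(\cdot,m)$ does not vanish identically modulo $p$ on the line $h\cdot x=0$. For $h\neq0$ the last two conditions fail only for the divisors of a nonzero integer of size $L^{O(1)}$. Hence
\begin{equation}\label{triv}
M_L(h,m)\ll\gcd(m)L^{3+\eps}\qquad(h\neq0).
\end{equation}
For $p\nmid\mathcal D(m)$, the Lang--Weil estimate gives $\sum_{D=0}\phi\ll p^{1/2}$ and $\sum\phi\ll p^{3/2}$. So $b(p;0,m)\ll p^{1/2}$ for these primes, and the terms with $h=0$ contribute $O(L^{21/2+\eps})$.

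Let $g$ be the greatest common divisor of $D((0,h_3,-h_2),m)$ and $D((h_3,0,-h_1),m)$. As polynomials in $(h,m)$, these two are irreducible and not proportional. We apply Lemma~\ref{gcd}(ii), Hilbert's irreducibility theorem and the bound for thin sets. They show that, apart from $O(L^{9-c})$ pairs $(h,m)$, the following hold: $h_3\neq0$, the sextic $f_h$ is separable, $g\leq L^{1-\theta}$, and \eqref{mono} is true over $\QQ$. The excluded pairs are handled by \eqref{triv}.

For the others, let $K=\QQ(t_1)$ and let $\psi$ be the character of the extension $K(\sqrt{-f_h(t_1)})/K$. By \eqref{mono}, we have $K\cap\QQ^{\mathrm{ab}}=\QQ$ and $-f_h(t_1)\notin\QQ^\times K^{\times2}$. Therefore $\psi_\chi=\psi\cdot(\chi\circ\mathrm N_{K/\QQ})$ is nontrivial for every Dirichlet character $\chi$. By \eqref{bp} and Weil's bound,
\[
b(p;h,m)=\sum_{\mathrm N\mathfrak p=p}\psi(\mathfrak p)+O(p^{-1/2})
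\]
unless $p$ divides a nonzero integer of size $L^{O(1)}$. Moreover $b(p;h,m)\ll1$ for $p\nmid g$. Comparing Euler products, we obtain
\[
\sum_q\mu^2(2q)\chi(q)b(q;h,m)q^{-s}=L(s,\psi_\chi)E(s),
\]
where $E$ is holomorphic and $O(g^2L^\eps)$ for $\Re(s)\geq3/4$. The conductor is $L^{O(1)}$. So \eqref{lind} and Perron's formula give $M_L(h,m)\ll g^2L^{3\theta+\eps}\leq L^{2+\theta+\eps}$, which completes the proof.
\end{proof}

\section{The universal torsor}

By the Lefschetz theorem, the geometric Picard group of $V$ is freely generated by the two hyperplane classes. The variety $F(x,y)=0$, with $x\neq0$ and $y\neq0$, is thus a universal torsor. Each rational point of $V$ lifts to exactly four pairs of primitive vectors. Let $\mathcal T$ be the set of $(x,y)\in\ZZ^3\times\ZZ^N$ such that $x$ is primitive, $F(x,y)=0$, $f(x)\neq0$ and $Q(y)\neq0$. We record the outcome.

\begin{lemma}\label{torsor}
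We have
\[
N_{U,H}(B)=\tfrac14\,\#\{(x,y)\in\mathcal T:\ \gcd(y)=1,\ |x|^2|y|^{N-2}\leq B\}.
\]
\end{lemma}

\section{Calculation of Peyre's constant}

Both projections of $V$ have fibres of positive dimension, so the hyperplane classes span the effective cone. Since $-K_V=\mathcal O(2,N-2)$, we get $\alpha(V)=1/(2(N-2))$. The Galois action on the Picard group is trivial, so $\beta(V)=1$. Put
\[
\sigma_p=\lim_{k\to\infty}p^{-(N+2)k}\,\#\{(x,y)\bmod p^k:\ p\nmid x,\ F(x,y)\equiv0\},\qquad \mathfrak S=\prod_p\sigma_p.
\]
Let $\mathfrak J(v,w)$ be the integral of $v(x)w(y)$ against the Leray measure on the real hypersurface $F=0$. We write $\mathfrak J$ when $v$ and $w$ are the indicator functions of the unit balls. Integrating along the fibres of the torsor, as in \cite[Section 3]{Sch}, we find that the local Tamagawa volumes are
\[
\omega_p=\Big(1-\frac1p\Big)^{-2}\Big(1-\frac1{p^{N-2}}\Big)\sigma_p,\qquad \omega_\infty=\frac{2(N-2)}4\,\mathfrak J.
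\]
Consequently
\begin{equation}\label{peyre}
c_{V,H}=\alpha(V)\,\omega_\infty\prod_p\Big(1-\frac1p\Big)^2\omega_p=\frac{\mathfrak S\mathfrak J}{4\zeta(N-2)}.
\end{equation}
This constant is positive because $V$ is rational.

\section{Proof of the main theorem}

\subsection{First steps of the proof}

Let $v$ and $w$ be smooth functions on $\RR^3$ and $\RR^N$, supported where $1/4\leq|\cdot|\leq2$, whose derivatives of order $j$ are $O_j(\Delta^{-j})$. Put
\[
S(X,Y)=\sum_{(x,y)\in\mathcal T}v(x/X)\,w(y/Y).
\]
Most of our work goes into the following estimate.

\begin{lemma}\label{key}
There are $\eta,\delta,C>0$ such that, for $1\leq X\leq Y^{1+\eta}$ and $Y^{-\eta}\leq\Delta\leq1$,
\[
S(X,Y)=\mathfrak S\,\mathfrak J(v,w)X^2Y^{N-2}+O(\Delta^{-C}X^{2-\delta}Y^{N-2}).
\]
\end{lemma}

The constant $\eta$ is chosen last. We write $a\lessapprox b$ for $a\ll Y^{C\eta}b$ with $C$ independent of $\eta$, which absorbs $Y^\eps$ and bounded powers of $\Delta^{-1}$. A quantity is \emph{negligible} if it is $O(Y^{-k})$ for every $k$. Let $\mathcal X$ be the set of primitive $x$ with $X/4\leq|x|\leq2X$ and $f(x)\neq0$. We set $u=x/X$ and $P=YX^{1/2}$.

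The affine variety $Q=0$ is irreducible, of dimension $N-3$ and degree $8$. By \cite{Pil} it has $O(Y^{N-4+1/8+\eps})$ integral points of size at most $2Y$. So we may drop the condition $Q(y)\neq0$.

We use the delta symbol of Duke, Friedlander and Iwaniec in the form of \cite[Theorem 1]{HB1}, and we call its kernel $\mathsf h(r,t)$. It vanishes unless $r\leq\max(1,2|t|)$. By \cite[Lemma 5]{HB1}, for all $i,j,k\geq0$,
\begin{equation}\label{kernel}
\partial_r^i\partial_t^j\,\mathsf h(r,t)\ll r^{-1-i-j}\big(r^k+\min(1,(r/|t|)^k)\big).
\end{equation}
After Poisson summation in $y$, and up to a factor $1+O(P^{-k})$, we have to estimate
\begin{equation}\label{delta}
\frac{Y^{N-2}}X\sum_{m\in\ZZ^N}\sum_{x\in\mathcal X}v(u)\,T(x,m),
\end{equation}
where
\begin{gather*}
T(x,m)=\sum_{q\ll P}\frac{S_q(x,m)}{q^N}\,J\Big(\frac qP,u,\frac{Ym}q\Big),\\
J(r,u,\xi)=\int w(y)\,\mathsf h(r,F(u,y))\,e(-\xi\cdot y)\dd y.
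\end{gather*}
Integration by parts gives $J\ll r^{-1}(r\Delta|\xi|)^{-k}$. So we may assume that $|m|\leq Y^{3\eta}X^{1/2}$.

Multiply $\mathsf h(r,t)$ by a fixed cutoff in $t$, equal to $1$ on the range of $F$, and call its Fourier transform $p_r(\beta)$. Then
\[
J(r,u,\xi)=\int p_r(\beta)G(\beta,\xi)\dd\beta,\qquad G(\beta,\xi)=\int w(y)\,e(\beta F(u,y)-\xi\cdot y)\dd y.
\]
We have $p_r(\beta)\ll(1+r|\beta|)^{-k}$ by \eqref{kernel}, and $p_r(\beta)=1+O(r(1+|\beta|)^C)$ by \cite[Lemma 9]{HB1}. The matrix $A(u)$ has $N-1$ eigenvalues of size $\asymp1$ and one of size $\asymp|f(u)|$. Diagonalizing it and using the Fourier transform of a Gaussian, we obtain
\[
G(\beta,\xi)\ll\Delta^{-C}(1+|\beta|)^{-N/2}\min(1+|\beta|,|f(u)|^{-1})^{1/2}.
\]
If $|\xi|\geq Y^{2\eta}$, then $G$ is negligible unless $|\beta|\gg|\xi|$. Hence, for $\xi\neq0$,
\begin{equation}\label{J}
J(r,u,\xi)\lessapprox|\xi|^{1-N/2}\min(r^{-1},|f(u)|^{-1})^{1/2}.
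\end{equation}
The same bound holds for $q\,\partial_qJ(q/P,u,Ym/q)$. Indeed, after one integration by parts, this replaces $w\mathsf h$ by $(Nw+y\cdot\nabla w)\mathsf h+w(r\partial_r+2t\partial_t)\mathsf h$.

We now treat $m=0$. Since $G(\beta,0)\ll\Delta^{-C}(1+|\beta|)^{-5/2}$, we have
\[
J(r,u,0)=\sigma(u)+O(\Delta^{-C}r^c),\qquad\sigma(u)=\int G(\beta,0)\dd\beta.
\]
The function $\sigma$ and its gradient are $O(\Delta^{-C})$. By Lemma~\ref{gauss}(i), $q^{-N}S_q(x,0)\ll q^{-3/2}$. Thus
\[
T(x,0)=\sigma(u)\sum_{q\leq X^{1/10}}q^{-N}S_q(x,0)+O(\Delta^{-C}X^{-\delta}).
\]
We add back the $O(X)$ primitive zeros of $f$, count the primitive $x$ in each class modulo $q$, and complete the sum over $q$. This gives
\[
\sum_{x\in\mathcal X}v(u)T(x,0)=\mathfrak S\,\mathfrak J(v,w)X^3+O(\Delta^{-C}X^{3-\delta}),
\]
which accounts for the main term of Lemma~\ref{key}. It remains to show that the contribution of $m\neq0$ to \eqref{delta} is $\lessapprox X^2Y^{N-2-\delta}$, with $\delta$ independent of $\eta$.

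\subsection{Summation over $q$}

If $D(x,m)=0$, then Lemma~\ref{gauss}(i) and \eqref{J} give $T(x,m)\lessapprox P(Y|m|)^{1-N/2}$. By Lemma~\ref{dual}, the contribution of these terms is $\lessapprox XP^{N/2}$. This is acceptable because $N>4$.

Let $\mathcal E$ be the contribution of the terms with $D=D(x,m)\neq0$. Put $\nu=0$ for $N$ even and $\nu=1/2$ for $N$ odd, and let
\[
\varpi(x,m)=\min\Big(P,\frac{\gcd(f(x),2D)}{|f(u)|}\Big)^{1/2}.
\]
The part of $q$ composed of primes dividing $2f(x)D$ takes $O(Y^\eps)$ values. So Lemma~\ref{gauss} gives
\[
\sum_{R<q\leq2R}|S_q(x,m)|\lessapprox R^{1+N/2+\nu}\min(R,\gcd(f(x),2D))^{1/2}.
\]
Together with \eqref{J}, this yields
\begin{equation}\label{abs}
\sum_qq^{-N}\big|S_q(x,m)J(q/P,u,Ym/q)\big|\lessapprox P^\nu(Y|m|)^{1-N/2}\varpi(x,m).
\end{equation}
By Lemma~\ref{tail} we have $\sum_{x\in\mathcal X}\varpi\lessapprox X^3+X^2P^{1/2}$. Therefore
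\begin{equation}\label{E}
\mathcal E\lessapprox\mathcal E_0+X^2P^{(N-1)/2+\nu},\qquad\mathcal E_0=X^3P^{N/2-1+\nu}.
\end{equation}
Since $P\lessapprox Y^{3/2}$, the second term is acceptable when $N>5+6\nu$, and the first when $N>6+6\nu$. This proves Lemma~\ref{key} for $N=8$ and $N\geq10$.

For $N\in\{6,9\}$ we have $\mathcal E_0=X^2Y^{N-2}(X/Y)^{N/3}$. Let $Z=Y^\kappa$, where $\kappa$ is a small constant chosen before $\eta$. The estimate \eqref{E} suffices when $X\leq Y/Z$. We may therefore assume that
\[
Y/Z\leq X\leq Y^{1+\eta},
\]
and we must save a power of $Y$ over $\mathcal E_0$. The terms with $|m|\leq X^{1/2}/Z$ already do so, by \eqref{abs}. In the present range Lemma~\ref{tail} also gives $\sum_{x\in\mathcal X}\varpi^{6/5}\lessapprox X^3$. H\"older's inequality then shows the following.
\begin{itemize}
\item[$(\ast)$] We may insert or remove any terms bounded as in \eqref{abs} for a set of pairs $(x,m)$ which has density $O(Z^{-c})$ in each dyadic range of $|m|\geq X^{1/2}/Z$.
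\end{itemize}

Let $N=9$. The pairs $(x,m)$ for which $D$ is a square form a thin set, which we remove by $(\ast)$. For the other pairs, \eqref{lind} gives
\[
\sum_{\substack{q\leq R\\ \gcd(q,2fD)=1}}\mu^2(q)\Big(\frac Dq\Big)\ll R^\theta Y^\eps.
\]
By Lemma~\ref{gauss}(iv) and partial summation, $T(x,m)$ then satisfies the bound \eqref{abs} with $\theta-1/2$ in place of $\nu=1/2$. This proves Lemma~\ref{key} for $N=9$.

\subsection{Summation over $x$}

We are left with $N=6$, where $\mathcal E_0=X^4Y^2$. Before applying Poisson summation in $x$, we reduce to moduli which are large and nearly squarefree.

By $(\ast)$ we may restrict $m$ to the set $\mathcal M$ defined by
\[
X^{1/2}/Z\leq|m|\leq Y^{3\eta}X^{1/2},\qquad\mathcal D(m)\neq0,\qquad\gcd(m)\leq Z.
\]
For the moment, we also impose the following conditions on $(x,m)$:
\begin{enumerate}
\item[(a)] $|f(u)|\geq1/Z$ and $|D(u,m/|m|)|\geq1/Z$;
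\item[(b)] $\gcd(f(x),D)\leq Z$ and $\gcd(D,\partial D/\partial x_1)\leq Z$;
\item[(c)] $D$ has no powerful divisor $s$ with $Z^4<s\ll P$.
\end{enumerate}
This is allowed by $(\ast)$. For (a), we use the usual bound for sublevel sets of polynomials, noting that $D(\cdot,m/|m|)$ has a coefficient of size $\gg1$ by Lemma~\ref{dual}. For (b), we cut the range into cubes and apply Lemma~\ref{gcd}(ii). Given (b), Lemma~\ref{gcd}(i) in the variable $x_1$ shows that (c) fails with density
\[
\lessapprox\sum_s\Big(\frac Zs+\frac1X\Big)\ll\frac1Z+\frac{P^{1/2}}X.
\]

\emph{Small moduli.} We claim that $J(r,u,\xi)$ is negligible when $r=q/P\leq Z^{-10}$ and $\xi=Ym/q$. By \eqref{kernel}, we may insert a smooth function of $F(u,y)$ which restricts the integral to $|F(u,y)|\leq r^{1/2}$. Let $\gamma=A(u)y$. Then $|\gamma|\gg1/Z$ by (a), and $D(u,\gamma)=f(u)F(u,y)$. So $D(u,\gamma/|\gamma|)\ll Z^{-3}$. By (a) again, the lines spanned by $\gamma$ and $m$ make an angle $\gg1/Z$. Hence $|\gamma\wedge\xi|\gg|\xi|/Z^2$, while $|\xi|\geq1/(rZ)\geq Z^9$.

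The vector fields $\gamma_i\partial/\partial y_j-\gamma_j\partial/\partial y_i$ are divergence free and annihilate $F(u,y)$. Applied to $\xi\cdot y$, they give the coordinates of $\gamma\wedge\xi$. Each integration by parts along them therefore gains a factor $O(Z^4/|\xi|)=O(Z^{-5})$, and the claim follows.

\emph{Powerful moduli.} Write $q=q_0q_1$, where $q_1$ is the product of the primes $p\parallel q$ with $p\nmid2f(x)$. Write also $q_0=q'q''$, where $q'$ is composed of primes dividing $2f(x)$, and $q''$ is powerful and coprime to $2f(x)$. Suppose that $S_q(x,m)\neq0$.

By Lemma~\ref{gauss}(ii) and (b), the prime powers in $q'$ of exponent at most $3$ have product $O(Z^3)$. By Lemma~\ref{gauss}(ii) and (c), the others have product at most $Z^{12}$. Condition (c) also gives $\gcd(q'',D)\leq Z^4q''^{1/2}$. So Lemma~\ref{gauss} yields
\[
S_{q_0}(x,m)\ll q'^4Z^{1/2}\cdot q''^{7/2}Z^4\ll Z^{12}q_0^{7/2}.
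\]
As $q_0$ is composed of primes dividing $2D$, the moduli with $q_0>Z^{30}$ contribute $\lessapprox R^4Z^{-3}$ to $\sum_{R<q\leq2R}|S_q|$. By \eqref{J} and (a), their total contribution is $\lessapprox\mathcal E_0Z^{-2}$.

\emph{Poisson summation.} We have now replaced $T(x,m)$ by
\[
T^\flat(x,m)=\sum_{q_0\leq Z^{30}}\frac{S'_{q_0}(x,m)}{q_0^6}\sum_{q_1}\frac1{q_1^3}\Big(\frac{-f(x)}{q_1}\Big)c_{q_1}(D)\,J\Big(\frac{q_0q_1}P,u,\frac{Ym}{q_0q_1}\Big).
\]
Here $q_1$ is squarefree and coprime to $2q_0$, with $P/Z^{10}<q_0q_1\ll P$. We have put $S'_{q_0}=S_{q_0}$ if every prime $p\parallel q_0$ divides $2f(x)$, and $S'_{q_0}=0$ otherwise. By $(\ast)$ we may drop (a), (b) and (c) again.

The formula for $T^\flat$ makes sense for all integral $x$ with $v(u)\neq0$, and it gives zero when $f(x)=0$. From now on $C$ is independent of $\kappa$. Trivially, $T^\flat\ll Z^CP^{-2}$ if $D\neq0$, and $T^\flat\ll Z^CP^{-1}$ in all cases. For $m\in\mathcal M$ the irreducible quintic $D(\cdot,m)$ has $O(X)$ zeros of size $O(X)$, so we may add these back.

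We detect the primitivity of $x$ by $\sum_{k\mid x}\mu(k)$. The terms with $k>K$ contribute $O(Z^C\mathcal E_0K^{-2})$, apart from the acceptable ones with $D=0$. So we may assume that $k\leq Z^C$. We then fix $k$, $q_0$ and the class of $x$ modulo $\ell=2kq_0$, at a cost $O(Z^C)$.

The function $v(u)J(q/P,u,Ym/q)$ has derivatives of order $j$ in $u$ and $\log q$ which are $O(Z^{C(j+1)})$. We apply Poisson summation in $x$ modulo $\ell q_1$, noting that only $\gcd(q_1,\ell)=1$ contributes. The frequencies $|h|>Z^CP/X$ are negligible. The complete sum is $q_1^2\,b(q_1;h,m)$ times a root of unity which depends on $q_1$ only modulo $\ell$. We expand the latter in Dirichlet characters and use partial summation in $q_1$. With $L=Z^CY^{1/2}$, and up to a negligible error, the resulting contribution to $\mathcal E$ is
\[
\ll Z^C\,\frac{Y^4}X\cdot\frac{X^3}{P^4}\sum_{|h|\leq L}\sum_{m\in\mathcal M}M_L(h,m)\ll Z^CL^{12-c_0}\ll Z^CY^{6-c_0/2},
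\]
by Lemma~\ref{hecke}. Since $X^2Y^4\geq Y^6/Z^2$, this is acceptable once $\kappa$ is small enough. Lemma~\ref{key} is proved.

\subsection{Conclusion}

Let $R(X,Y)$ be the number of $(x,y)\in\mathcal T$ with $|x|\leq X$ and $|y|\leq Y$.

\begin{lemma}\label{box}
For all $X,Y\geq1$, we have
\[
R(X,Y)=\mathfrak S\mathfrak J\,X^2Y^{N-2}\big(1+O(\min(X,Y)^{-\delta})\big).
\]
\end{lemma}

\begin{proof}
Suppose first that $X\ll Y^{1+\eta/2}$, and let $Y_0=X^{1/(1+\eta)}$. Cut the range into dyadic annuli. For those with $|y|\geq Y_0$, we approximate the indicator functions from above and below by weights with $\Delta=X^{-c}$, and we apply Lemma~\ref{key}. By homogeneity, this changes the singular integral by a factor $1+O(\Delta)$. Any smaller $y$ can be multiplied by a power of $2$ so as to have size $\asymp Y_0$. Hence these $y$ contribute $O(X^2Y_0^{N-2}\log2X)$, and the lemma follows in this case.

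Suppose now that $X\geq Y^{1+\eta/2}$. For $Q(y)\neq0$, the integral solutions of $x\cdot Q(y)=0$ form a lattice $\Lambda_y$ of rank two. Its determinant is $O(Y^2)$, so its first minimum $\lambda(y)$ is $O(Y)$. The number of its primitive vectors of norm at most $X$ is
\[
\frac{6X^2}{\pi\det\Lambda_y}+O\Big(\frac{X\log2X}{\lambda(y)}\Big).
\]
There are $O(X)$ primitive zeros of $f$ of norm at most $X$, and each accounts for $O(Y^{N-2+\eps})$ vectors $y$. Combining this remark with the first case, we see that $\lambda(y)\leq\lambda$ holds for $O(\lambda^2Y^{N-2+\eps})$ vectors $|y|\leq Y$. Therefore
\[
R(X,Y)=X^2\gamma(Y)+O(X^{1+\eps}Y^{N-1}),
\]
where $\gamma(Y)$ does not depend on $X$. Taking $X=Y^{1+\eta/2}$ and comparing with the first case, we find that $\gamma(Y)=\mathfrak S\mathfrak J\,Y^{N-2}(1+O(Y^{-\delta}))$. This completes the proof.
\end{proof}

By M\"obius inversion in $y$, together with Lemmas~\ref{torsor} and~\ref{box} and the equality \eqref{peyre}, the number of points of $U(\QQ)$ with $|x|^2\leq s$ and $|y|^{N-2}\leq t$ is
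\[
c_{V,H}\,st\,\big(1+O(\min(s,t)^{-\delta})\big).
\]
We finish with the hyperbola method. For $s\leq B^{1/2}/2$, cut the range $s<|x|^2\leq2s$ into $\lceil s^{\delta/2}\rceil$ equal intervals. Applying the last estimate at their endpoints, we find that this range contains
\[
c_{V,H}B\log2+O(Bs^{-\delta/2})
\]
points of height at most $B$. Hence the points with $|x|^2\leq B^{1/2}$ contribute $\frac12c_{V,H}B\log(B)+O(B)$. The same holds for the points with $|y|^{N-2}\leq B^{1/2}$. Every point of height at most $B$ satisfies one of these two conditions, and $O(B)$ points satisfy both. This proves Theorem~\ref{main}.

\end{document}
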